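\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Hv}{\mathbf H}
\newcommand{\w}{\mathcal W}
\newcommand{\cn}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\ep}{\varepsilon}
\newcommand{\dv}{\,dvol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Length}{Length}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{\Large\sc sharp width and diameter estimates\\ in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\parskip 8pt
\parindent 0pt
\maketitle

\begin{abstract}
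We give the sharp bound for the mean width of a closed $m$-manifold immersed in
$\R^n$ in terms of $\int|\Hv|^{m-1}$, for all $2\leq m<n$, and the sharp bound for
its diameter when $m\leq 4$. This proves Topping's diameter conjecture in every
codimension. We also prove Miura's conjecture on minimal surfaces in every
codimension, even for the intrinsic diameter, and show that the intrinsic version of
Topping's conjecture is false.
\end{abstract}

\section{Introduction}

\subsection{Background}

Throughout, $M$ is a compact connected manifold, smoothly immersed in Euclidean space
and not necessarily orientable. Its mean curvature vector $\Hv$ is normalised to have
length one on a unit sphere. We write $\diam(M)$ and $\diam_{int}(M)$ for the
extrinsic and intrinsic diameters, and
$\w_M(e)=\max_{x,y\in M}\langle x-y,e\rangle$ for the width in the direction $e$.

Topping conjectured in \cite{T98} that $\int_M|\Hv|\dv>\pi\diam(M)$ for closed
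surfaces in $\R^3$. He recently settled the embedded case \cite{T26} by showing that
\begin{equation}\label{topping}
\int_M H_+\dv\geq\frac12\int_{S^2}\w_M(e)\,d\sigma(e)>\pi\diam(M),
\end{equation}
where $H_+$ is the positive part of the mean curvature for the outward normal. Miura
\cite{M26} then reduced the immersed case in $\R^3$ to \eqref{topping}. Both papers
also treat surfaces with boundary, and between them they prove the case $n=3$ of
Miura's conjecture \cite{M22} that a compact minimal surface in $\R^n$ has boundary
length at least twice its diameter. Earlier sharp results concerned convex, constant
mean curvature or axisymmetric surfaces. We refer to \cite{T26} for an account of
these, including work of Helmers, of Miura and, in higher dimensions, of
Li--Wan--Zhang.

The arguments of \cite{T26,M26} rest on the mean-convex hull of a three-dimensional
solid, and they control only extrinsic quantities. Without sharp constants much more
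is known. Topping \cite{T08} proved that every closed $m$-manifold immersed in $\R^n$
satisfies
\begin{equation}\label{cmh}
\diam_{int}(M)\leq C(m)\int_M|\Hv|^{m-1}\dv,
\end{equation}
and there are versions with boundary due to Menne--Scharrer \cite{MS} and Miura
\cite{M22}. One would like to know how much of the sharp theory survives in higher
codimension, in higher dimension, and for the intrinsic diameter. We address all
three questions.

\subsection{New results}

Let $\omega_k$ be the volume of the unit ball in $\R^k$.

\begin{defn}
The \emph{normalised mean width} of $M\subset\R^n$ is
$$V(M):=\frac1{2\omega_{n-1}}\int_{S^{n-1}}\w_M(e)\,d\sigma(e).$$
\end{defn}
The normalisation assigns to a line segment its length, whatever the value of $n$.

\begin{thm}[Main theorem]\label{main}
Let $M$ be a closed $m$-dimensional manifold immersed in $\R^n$, where $2\leq m<n$.
Then
\begin{equation}\label{main_est}
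\int_M|\Hv|^{m-1}\dv\geq\omega_mV(M)>\omega_m\diam(M).
\end{equation}
Round spheres give equality in the first inequality, and for $m\geq3$ nothing else
does. If $M$ is an embedded hypersurface, then $|\Hv|$ may be replaced by $H_+$ in
\eqref{main_est}.
\end{thm}

For $m=2$ and $n=3$ we recover \eqref{topping} and its extension by Miura. For $m=2$
and general $n$ we obtain Topping's conjecture in every codimension. When $m\geq3$,
passing through the mean width loses the best diameter constant, but a weighted form
of the argument recovers it in two further dimensions. Let
$$c_m:=\Big(\frac{m-1}{m}\Big)^{m-1}m\,\omega_m$$
be the integral of $|\Hv|^{m-1}$ over a unit length of the cylinder
$S^{m-1}\times\R$. Thus $c_2=\pi$, $c_3=\frac{16\pi}9$ and $c_4=\frac{27\pi^2}{32}$.

\begin{thm}[Sharp diameter estimate]\label{diam_thm}
Let $M$ be a closed manifold of dimension $m\in\{2,3,4\}$ immersed in $\R^n$. Then
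\begin{equation}\label{diam_est}
\diam(M)<\frac1{c_m}\int_M|\Hv|^{m-1}\dv.
\end{equation}
\end{thm}
Long capped cylinders show that the constant is optimal for each $n>m$.

\begin{rmk}
The restriction on $m$ is necessary, for an elementary reason. Put $k=m-1$. On the
hypersurface of revolution with radius $r(z)$, the integral of $|\Hv|^{m-1}$ equals
$$c_m\int\Big|1-\frac{rr''}{k(1+r'^2)}\Big|^k(1+r'^2)^{\frac{1-k}2}dz.$$
For $r=1+\ep\cos z$ the integrand has mean
$1+\frac{\ep^2}4(4-k-\frac1k)+O(\ep^3)$. Capping off many periods therefore violates
\eqref{diam_est} whenever $m\geq5$. We do not determine the best diameter constant in
those dimensions.
\end{rmk}

The estimate of \cite{T26,M26} for surfaces with boundary also holds, with the same
sharp coefficients, in every codimension.

\begin{thm}[The case with boundary]\label{bdry_thm}
Let $M$ be a compact surface with boundary, immersed in $\R^n$, $n\geq3$. Then
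$$\int_M|\Hv|\dv+\frac\pi2\Length(\partial M)\geq\pi V(M)>\pi\diam(M).$$
\end{thm}

The mean width gives no control on intrinsic distances, and our next result has a
different proof.

\begin{thm}[Intrinsic diameter]\label{int_thm}
Let $M$ be a compact surface immersed in $\R^n$. Then
$$\diam_{int}(M)\leq\int_M|\Hv|\dv+\frac12\Length(\partial M).$$
If $M$ is closed, then $\diam_{int}(M)\leq\frac12\int_M|\Hv|\dv$.
\end{thm}

Thin planar strips show that the coefficient of the boundary length is optimal. In
particular, Miura's conjecture holds in full, and in a stronger form.

\begin{cor}
Every compact connected minimal surface $M$ immersed in $\R^n$ satisfies
$$\Length(\partial M)\geq2\diam_{int}(M)\qquad\text{and}\qquad
\Length(\partial M)>2\diam(M).$$
\end{cor}

One might now expect Topping's inequality to hold for the intrinsic diameter too. It
does not.

\begin{thm}\label{counter}
There is a smoothly embedded sphere $M\subset\R^3$ with $H>0$ for which
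$$\diam_{int}(M)>\frac1\pi\int_M H\dv.$$
\end{thm}
The best constant $C(2)$ in \eqref{cmh} therefore lies in $(\frac1\pi,\frac12]$. Its
exact value remains open.

In place of a hull, the proofs of Theorems \ref{main}, \ref{diam_thm} and
\ref{bdry_thm} use the \emph{component function} of J.~Li and X.~Li \cite{LL1}, a
majorant of the support function that counts components of superlevel sets of height
functions. They introduced it to prove the Minkowski inequality, and showed
\cite[Theorem 7.9]{LL1} that for a generic embedded surface in $\R^3$, applying
$\Delta_{S^2}+2$ to it gives at most the Gauss image of $2H_+dvol$. Their companion
paper \cite{LL2} has a related argument for $(m-1)$-convex embedded spheres in
$\R^{m+1}$. What we add is a bound on the whole Hessian of this function, for
immersions of any dimension and codimension, together with the weights that lead to
$c_m$. A short Mayer--Vietoris argument replaces their classification of the
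singularities of the Gauss map.

\section{Proofs}

Let $K$ be a compact connected manifold, possibly with boundary. Eventually $K$ will
be either $M$ or the region that $M$ encloses. For continuous $f:K\to\R$, let $b_f(t)$
be the number of components of $\{f>t\}$, and set
$$\Phi(f):=T+\int_T^\infty b_f(t)\,dt,$$
which is independent of the choice of $T<\min f$. Clearly $\Phi(f)\geq\max f$, and
$\Phi(\lambda f+c)=\lambda\Phi(f)+c$ for constants $\lambda>0$ and $c\in\R$. We need
two more properties. The second is a simple form of the stability of persistent
homology \cite{CEH}.

\begin{lem}
Let $f_1,f_2:K\to\R$ be continuous. Then
\begin{equation}\label{supermod}
\Phi(f_1)+\Phi(f_2)\leq\Phi(\max\{f_1,f_2\})+\Phi(\min\{f_1,f_2\}).
\end{equation}
If $f_1$ has at most $N$ local maximum points, then
\begin{equation}\label{stable}
\Phi(f_1)\leq\Phi(f_2)+2N\|f_1-f_2\|_\infty.
\end{equation}
\end{lem}

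\begin{proof}
With $U_i=\{f_i>t\}$, the Mayer--Vietoris sequence
$$H_0(U_1\cap U_2)\to H_0(U_1)\oplus H_0(U_2)\to H_0(U_1\cup U_2)$$
is exact, so the rank of the middle term is at most the sum of the other two ranks.
Integrating in $t$ gives \eqref{supermod}.

Let $\delta=\|f_1-f_2\|_\infty$. On each component $U$ of $\{f_1>t\}$, the function
$f_1$ attains its supremum at a local maximum point. If this supremum exceeds
$t+2\delta$, then $U$ meets the subset $\{f_2>t+\delta\}$ of $\{f_1>t\}$, and so
contains one of its components. Hence $b_{f_1}(t)$ is at most $b_{f_2}(t+\delta)$ plus
the number of local maximum points of $f_1$ with value in $(t,t+2\delta]$. Integrating
gives \eqref{stable}.
\end{proof}

Along a line of functions, $f\mapsto\max f$ can have convex corners. The next lemma
says that $\Phi$ cannot, however degenerate the critical points may be.

\begin{lem}[No convex corners]\label{corner}
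Let $f,g:K\to\R$ be smooth. Suppose that the set $C$ of critical points of $f$ and of
$f|_{\partial K}$ is finite, and that $f+\tau g$ has at most $N$ local maximum points
whenever $|\tau|$ is small. Then
$$\limsup_{\tau\downarrow0}
\frac{\Phi(f+\tau g)+\Phi(f-\tau g)-2\Phi(f)}{\tau}\leq0.$$
\end{lem}

\begin{proof}
We fold $g$ repeatedly. Set $g_0=g$ and $g_{j+1}=|g_j-a_j|$, where $a_j\notin g_j(C)$
is chosen within $2^{-j}$ of the midpoint of the range of $g_j$. Then
$0\leq g_{j+1}\leq\frac12(\max g_j-\min g_j)+2^{-j}$, so $\|g_j\|_\infty\to0$. For
$\tau>0$, the maximum and minimum of the two functions $f\pm\tau(g_j-a_j)$ are
$f\pm\tau g_{j+1}$. By \eqref{supermod} and induction,
$$\Phi(f+\tau g)+\Phi(f-\tau g)\leq\Phi(f+\tau g_j)+\Phi(f-\tau g_j).$$
Fix $j$. Each point of $C$ has an open neighbourhood on which $g_j$ differs from $g$
or from $-g$ by a constant. Outside these neighbourhoods, the gradients of $f$ and
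$f|_{\partial K}$ are bounded away from zero. Since $g_j$ is Lipschitz,
$f\pm\tau g_j$ has no local maximum there for small $\tau$. Thus every local maximum
point of $f\pm\tau g_j$ is one of $f+\tau g$ or of $f-\tau g$, and there are at most
$2N$ of them. By \eqref{stable},
$\Phi(f\pm\tau g_j)\leq\Phi(f)+4N\tau\|g_j\|_\infty$. The $\limsup$ is therefore at
most $8N\|g_j\|_\infty$, and we let $j\to\infty$.
\end{proof}

Now let $X:K\to\R^n$ be an immersion, with $2\leq\dim K\leq n$. For $e\in\R^n$, not
necessarily of unit length, define
$$h_e:=\langle X,e\rangle,\qquad F_0(e):=\max_K h_e,\qquad F(e):=\Phi(h_e).$$
Thus $F_0$ is the support function and $F$ is the component function. Both are
positively homogeneous of degree one, and $F\geq F_0$.

Let $\cn$ be the disjoint union of the normal bundles
$NS=\{(x,e):x\in S,\ e\perp T_xS\}$ of those $S\in\{K,\partial K\}$ that have
dimension less than $n$. It is an $n$-manifold, possibly with boundary, and carries
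the measure $de\,dvol_S(x)$. At $(x,e)\in NS$, let $A=A(x,e)$ be minus the Hessian of
$h_e|_S$ at its critical point $x$. Then $A$ is linear in $e$, and
$$\tr A=(\dim S)\langle-\Hv_S,e\rangle.$$
The Gauss map $\Pi:\cn\to\R^n$, $\Pi(x,e)=e$, is proper and has Jacobian $|\det A|$.
We write $\cof A$ for the cofactor matrix, which is $(\det A)A^{-1}$ when $A$ is
invertible and is $1$ when $\dim S=1$. We write $v^\top$ for the projection of
$v\in\R^n$ onto $T_xS$, and $\eta$ for the outward unit conormal along $\partial K$.
Finally, let $\cn^*\subset\cn$ consist of the points at which $A$ has at most one
nonpositive eigenvalue and, in the case $S=\partial K$, also
$\langle e,\eta\rangle>0$.

Call $X$ \emph{admissible} if $K$, $\partial K$ and $X$ are real analytic and $\det A$
does not vanish identically on any component of $\cn$. Every smooth immersion is a
$C^2$ limit of admissible ones. Indeed, the condition on $\det A$ is $C^2$-open, and
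is achieved by a small quadratic perturbation in a normal direction near one point of
each component of each $S$. Moreover, by Whitney \cite{W}, a closed smooth manifold
has an analytic structure in which analytic functions are $C^2$-dense. We apply this
to the double of $K$ (or to $K$ if it is closed), approximating a defining function of
$K$ and an extension of $X$.

The following lemma takes the place of the Crofton formula in \cite{T26}.

\begin{lem}[Hessian of the component function]\label{hess}
If $X$ is admissible, then $F$ is locally integrable, and there is a measurable set
$\cR\subset\cn^*$ such that
\begin{equation}\label{hess_est}
\int_{\R^n}F\,\partial_v^2\psi\,de\leq\int_{\cR}\psi(e)\,\cof A(v^\top,v^\top)
\end{equation}
for every unit vector $v$ and every nonnegative Schwartz function $\psi$ on $\R^n$.
\end{lem}

\begin{proof}
\emph{Step 1: generic points.} Let $Z\subset\R^n$ consist of the origin, the critical
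values of $\Pi$, and $\Pi(\partial\cn)$. This is a closed null set. Over a ball
disjoint from $Z$, the map $\Pi$ has finitely many analytic inverse branches
$(x_i(e),e)$. Differentiating the critical point equation gives
$\partial_vx_i=A^{-1}v^\top$, so the critical values $t_i(e)=h_e(x_i(e))$ satisfy
\begin{equation}\label{branch}
\partial_vt_i=\langle X(x_i),v\rangle,\qquad\partial_v^2t_i=A^{-1}(v^\top,v^\top).
\end{equation}
For $e\notin Z$, Morse theory on manifolds with boundary \cite{B} describes
$\{h_e\geq t\}$ up to homotopy as $t$ decreases. One cell is attached for each
interior critical point, and one for each critical point of $h_e|_{\partial K}$ with
$\langle e,\eta\rangle>0$. Its dimension is the number of negative eigenvalues of $A$.
Attach the cells one at a time. A $0$-cell adds a component, a $1$-cell removes one or
none, and other cells do not affect the count. Hence
$b_{h_e}(t)=\sum_{t_i>t}\epsilon_i$ for regular $t$, where $\sum\epsilon_i=1$, and so
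\begin{equation}\label{sum}
F(e)=\sum_i\epsilon_it_i(e).
\end{equation}
Here each $\epsilon_i$ is either $0$ or the sign of $\det A(x_i,e)$, and it vanishes
unless $(x_i,e)\in\cn^*$. In particular $|F(e)|\leq\|X\|_\infty|e|\,\#\Pi^{-1}(e)$,
which is locally integrable by the area formula.

On our ball, $F$ is continuous by \eqref{stable}, and there are only finitely many
candidates for the right-hand side of \eqref{sum}. Two candidates that are not
identical agree only on a relatively closed null set, by analyticity. We can therefore
cover almost all of $\R^n$ by countably many disjoint open balls, on each of which
\eqref{sum} holds with constant $\epsilon_i$. Let $\cR$ be the union of the branches
over these balls for which $\epsilon_i\neq0$. On them,
$\epsilon_i|\det A|A^{-1}=\cof A$. By \eqref{branch} and the area formula, the
pointwise second derivative $F_{vv}$, defined almost everywhere, satisfies
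\begin{equation}\label{ac}
\int_{\R^n}\psi F_{vv}\,de=\int_\cR\psi(e)\,\cof A(v^\top,v^\top),
\end{equation}
with both integrals absolutely convergent.

\emph{Step 2: generic lines.} Compose $\Pi$ with the projection onto $v^\perp$, and
apply Sard's theorem on $\cn$ and on $\partial\cn$. We find that almost every line
$\ell$ parallel to $v$ misses the origin and has as its preimage $\Pi^{-1}(\ell)$ an
analytic curve transverse to $\partial\cn$. By admissibility $\{\det A=0\}$ is null in
$\cn$, so by the coarea formula it meets almost every such curve in a set of length
zero. By analyticity that set has no accumulation point. Fix a line $\ell$ with these
properties. Then $\ell\cap Z$ is locally finite.

Take any $e_0\in\ell$ and parametrise $\ell$ as $e_0+\tau v$. On the curve
$\Pi^{-1}(\ell)$, the function $\tau$ is proper, analytic and nowhere locally
constant. Hence $\Pi^{-1}(e_0)$ is finite, and near each of its points $\pm\tau$ is a
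power of an analytic coordinate on the curve. This has two consequences. First,
$\#\Pi^{-1}(e_0+\tau v)$ is bounded for small $|\tau|$, so $F|_\ell$ is continuous by
\eqref{stable}. Second, for some integer $q\geq1$, on each side of $\tau=0$ the
branches $x_i$ and $t_i$ are analytic functions of $|\tau|^{1/q}$, up to and including
$\tau=0$.

On a short enough interval on either side of $0$, two candidates in \eqref{sum} are
therefore identical or nowhere equal, and so $F$ coincides with a single one. By
\eqref{branch}, its derivative is absolutely continuous up to $\tau=0$. The jump of
the derivative at $\tau=0$ is nonpositive, by Lemma \ref{corner} with $f=h_{e_0}$ and
$g=h_v$.

Since $e_0$ was arbitrary, $(F|_\ell)''\leq F_{vv}$ as distributions on $\ell$.
Fubini's theorem and \eqref{ac} now give \eqref{hess_est} for compactly supported
$\psi$. The general case follows by cutting off, since $F$ is homogeneous.
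\end{proof}

The cofactor matrix is not controlled by the mean curvature in general, but on $\cn^*$
it is, from above.

\begin{lem}\label{alg}
Let $m\geq2$, let $A$ be a symmetric $m\times m$ matrix with at most one nonpositive
eigenvalue, and let $\xi\in\R^m$ satisfy $|\xi|\leq1$. Then
\begin{equation}\label{alg_est}
\tr\cof A+(m-2)\cof A(\xi,\xi)\leq\frac{(\tr A)_+^{m-1}}{(m-|\xi|^2)^{m-2}}.
\end{equation}
If $m\geq3$, $\xi=0$ and $\tr A>0$, then equality forces $A$ to be a multiple of the
identity.
\end{lem}

\begin{proof}
Let $\lambda_1\leq\dots\leq\lambda_m$ be the eigenvalues, so that $\lambda_2>0$. Put
$k=m-1$ and $c=1+(k-1)|\xi|^2$, and scale so that $\lambda_2+\dots+\lambda_m=k$. Write
$\Lambda=\lambda_2\cdots\lambda_m$ and $\Sigma=\sum_{j\geq2}\lambda_j^{-1}$. The
inequalities of Maclaurin and Cauchy--Schwarz give $\Lambda\leq1$,
$\Lambda\Sigma\leq k$ and $\Sigma\geq k$. The largest eigenvalue of $\cof A$ is
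$\Lambda$, so the left-hand side of \eqref{alg_est} is at most
$$\Lambda(c+\lambda_1\Sigma)\leq(c+k\lambda_1)_+.$$
Here we use $\Lambda\Sigma\leq k$ if $\lambda_1\geq0$, and $\Sigma\geq k$ if
$\lambda_1<0$. Now set $y=\tr A=k+\lambda_1$ and $y_0=m-|\xi|^2$. By convexity,
$$y_+^k\geq y_0^{k-1}\big(ky-(k-1)y_0\big)=y_0^{k-1}(c+k\lambda_1),$$
which proves \eqref{alg_est}. In the stated case of equality, strict convexity gives
$y=y_0=m$. Then the least eigenvalue $\lambda_1=1$ equals the mean of the others, so
all of them coincide.
\end{proof}

We will test Lemma \ref{hess} with the Gaussian
$\gamma(e)=(2\pi)^{-n/2}\exp(-|e|^2/2)$, and we record three facts about it. If $Q$ is
locally integrable and homogeneous of degree $j\geq0$, then polar coordinates give
\begin{equation}\label{homog}
\int_{\R^n}(|e|^2-n)Q\gamma\,de=j\int_{\R^n}Q\gamma\,de.
\end{equation}
Next,
\begin{equation}\label{Vgauss}
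V(K)=\sqrt{2\pi}\int_{\R^n}F_0\gamma\,de,
\end{equation}
because both sides are fixed multiples of $\int\w_K\,d\sigma$, and they agree on
segments. Finally, a standard normal variable $Y$ has
$\mathbb E\,Y_+^{m-1}=2^{(m-3)/2}\Gamma(\frac m2)/\sqrt\pi$, while
$m\omega_m=2\pi^{m/2}/\Gamma(\frac m2)$. So for $M$ of dimension $m$,
\begin{equation}\label{fibre}
\sqrt{2\pi}\int_{N_xM}\langle-\Hv,e\rangle_+^{m-1}\gamma\,de
=(2\pi)^{\frac{1-m}2}|\Hv|^{m-1}\,\mathbb E\,Y_+^{m-1}=\frac{|\Hv|^{m-1}}{m\omega_m}.
\end{equation}

\begin{proof}[Proof of the main Theorem \ref{main}]
Consider first any admissible $X:K\to\R^n$. Take $\psi=\gamma$ in \eqref{hess_est} and
sum over an orthonormal basis of vectors $v$. Since $\Delta\gamma=(|e|^2-n)\gamma$, we
have $\int F\Delta\gamma=\int F\gamma\geq\int F_0\gamma$ by \eqref{homog}. Hence
\begin{equation}\label{master}
V(K)\leq\sqrt{2\pi}\int_{\cn^*}(\tr\cof A)_+\,\gamma.
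\end{equation}
Now take $K=M$. Lemma \ref{alg} with $\xi=0$ gives
\begin{equation}\label{pointwise}
1_{\cn^*}(\tr\cof A)_+\leq m\langle-\Hv,e\rangle_+^{m-1}.
\end{equation}
The left-hand side is a continuous function of $A$, because
$\tr\cof A=\lambda_1\lambda_3\cdots\lambda_m\leq0$ when the second smallest eigenvalue
$\lambda_2$ is zero. By approximation, \eqref{master} therefore holds for every smooth
immersion of $M$. Together with \eqref{pointwise} and \eqref{fibre}, it gives the first
inequality of \eqref{main_est}.

For the second, put $d=\diam(M)$ and choose coordinates in which $M$ contains the
points $(\pm\frac d2,0,\dots,0)$. Writing $e_1$ for the first coordinate of $e$, we
have
\begin{equation}\label{segment}
F_0(e)\geq\tfrac d2|e_1|,\quad\text{with strict inequality on a nonempty open set,}
\end{equation}
because $M$ is not contained in a segment. Thus $V(M)>d$ by \eqref{Vgauss}.

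If $M$ is an embedded hypersurface, take $K$ to be the compact region that it bounds,
so that $V(K)=V(M)$. Now $\cn^*$ contains only points $(x,r\eta)$ with
$x\in\partial K$ and $r>0$, and there $\langle-\Hv,e\rangle_+=rH_+$. The same argument
thus gives \eqref{main_est} with $H_+$ in place of $|\Hv|$.

By \eqref{Vgauss}, $V$ is unchanged if we enlarge the ambient space, so the unit
sphere has $\omega_mV(S^m)=|S^m|$ and gives equality. Conversely, suppose that $m\geq3$
and that equality holds. By continuity, \eqref{pointwise} is an equality throughout
$NM$. If $\Hv(x)\neq0$, then Lemma \ref{alg} makes $A(x,e)$ a multiple of the identity
for all $e$ in an open half-space of $N_xM$, and so for all $e\in N_xM$. A component of
the nonempty open set $\{\Hv\neq0\}$ is thus totally umbilic. It therefore lies in a
round $m$-sphere and has constant $|\Hv|$, so it is also closed, and is all of $M$.
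Hence $M$ covers that sphere, and does so once because the sphere is simply connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bdry_thm}]
The strict inequality follows from \eqref{segment}. For the other, we may assume that
the immersion is admissible, and apply \eqref{master} with $K=M$. As above, $NM$
contributes at most $\frac1\pi\int_M|\Hv|\dv$ to the right-hand side. Over each point of
the curve $\partial M$, the part of $\cn^*$ in $N\partial M$ is half of a hyperplane,
on which $\cof A=1$ and $\sqrt{2\pi}\int\gamma=\frac12$. So $N\partial M$ contributes
$\frac12\Length(\partial M)$.
\end{proof}

So far we have used only the trace of \eqref{hess_est}. To make the cylinder extremal
rather than the sphere, we give extra weight to the second derivative along a diameter.

\begin{proof}[Proof of Theorem \ref{diam_thm}]
Let $v$ be the first coordinate vector and write $t=e_1$. Define
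$$\mathcal L=\Delta+(m-2)\partial_v^2,\qquad\psi=(1+bt^2)\gamma,$$
where $b=0$ for $m=2,3$, and $b=\frac16$ for $m=4$. Then
\begin{align*}
\Delta\psi&=\big[2b-4bt^2+(|e|^2-n)(1+bt^2)\big]\gamma,\\
\partial_v^2\psi&=\big[2b-1+(1-5b)t^2+bt^4\big]\gamma.
\end{align*}
Suppose for now that the immersion of $K=M$ is admissible. When integrating against
$F$, \eqref{homog} lets us replace the first bracket by $1+2b-bt^2$. Therefore
$\int F\mathcal L\psi=\int FW_m\gamma$, where
$$W_2=1,\qquad W_3=t^2,\qquad W_4=\tfrac16t^2+\tfrac13t^4.$$
These weights are positive almost everywhere. Put $s=1-|v^\top|^2$, a function on $M$.
Since $F\geq F_0$, Lemma \ref{hess} and Lemma \ref{alg} with $\xi=v^\top$ give
\begin{equation}\label{weighted}
\int_{\R^n}F_0W_m\gamma\,de\leq\int_M\frac{m^{m-1}}{(m-1+s)^{m-2}}
\int_{N_xM}(1+bt^2)\langle-\Hv,e\rangle_+^{m-1}\gamma\,de\dv.
\end{equation}
We claim that the right-hand side does not decrease if $s$ and $b$ are both replaced by
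zero. This is clear for $m=2,3$. For $m=4$, fix $x$ with $\Hv\neq0$, and let $e$ be a
standard Gaussian vector in $N_xM$. We can write $\langle-\Hv,e\rangle=|\Hv|Y$ and
$t=\alpha Y+\beta Y'$, where $Y,Y'$ are independent standard normal variables and
$\alpha^2+\beta^2=s$. Since $\mathbb E\,Y_+^5=4\,\mathbb E\,Y_+^3$,
$$\mathbb E[t^2Y_+^3]=(4\alpha^2+\beta^2)\,\mathbb E\,Y_+^3\leq4s\,\mathbb E\,Y_+^3.$$
The claim follows because $(1+\frac23s)/(3+s)^2\leq\frac19$.

By \eqref{fibre}, we conclude that
$$\sqrt{2\pi}\int_{\R^n}F_0W_m\gamma\,de\leq\frac{m-1}{c_m}\int_M|\Hv|^{m-1}\dv.$$
By approximation this holds for all smooth immersions. Now position $M$ as in
\eqref{segment}. The integrals of $|t|$, $|t|^3$ and $|t|^5$ against
$\sqrt{2\pi}\,\gamma$ are $2$, $4$ and $16$. So in each of the three cases the
left-hand side is strictly greater than $(m-1)\diam(M)$.
\end{proof}

We turn to the intrinsic diameter, for which we slice $M$ by the level sets of a Green
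function. Such slicing was used by Topping \cite{T97} to find the best constant in
Wente's inequality. Let $M$ be a compact connected Riemannian surface with distinct
interior points $p$ and $q$, and let $G$ solve
$$\Delta G=\delta_p-\delta_q,\qquad\partial_\eta G=0\text{ on }\partial M.$$
Write $\Gamma_s=\{G=s\}$. Testing the equation with the distance from $p$, and using
the coarea formula, gives
\begin{equation}\label{distG}
\operatorname{dist}_M(p,q)\leq\int_M|\nabla G|\dv=\int_\R\Length(\Gamma_s)\,ds.
\end{equation}
The next estimate was suggested by the bound of Passare--Rullg{\aa}rd \cite{PR} on the
area of an amoeba, and by Serre's compensated integrability \cite{S}. Its proof uses
neither result.

\begin{lem}\label{mult}
For smooth $h:M\to\R$, let $N(s,u)$ be the number of points at which $G=s$ and $h=u$.
Then
$$2\iint_{\R^2}N(s,u)^2\,du\,ds\leq\int_M|\Delta h|\dv
+\int_{\partial M}|\partial_\eta h|\,dl.$$
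\end{lem}

\begin{proof}
In suitable conformal coordinates, $G=\pm\frac1{2\pi}\log|z|$ near $p$ and $q$. Near a
critical point, $G$ is a constant plus $\operatorname{Re}z^j$, after reflection if the
point lies on $\partial M$. Hence there are finitely many critical points, the length
of $\Gamma_s$ within distance $r$ of them is $O(r)$ uniformly in $s$, and
$\Length(\Gamma_s)\to0$ as $s\to\pm\infty$.

For regular $s$, the measure $d\theta=|\nabla G|\,dl$ on $\Gamma_s$ has mass one, by
the divergence theorem. Over an interval $J$ of regular values, the field
$\nabla G/|\nabla G|^2$ is tangent to $\partial M$, and its flow preserves $d\theta$
because $G$ is harmonic. This identifies $G^{-1}(J)$ with $J\times\Gamma$, where
$\Gamma$ is a compact, possibly disconnected, one-manifold. The metric becomes
$|\nabla G|^{-2}(ds^2+d\theta^2)$.

Let $\beta:\R\to[-1,1]$ be smooth, odd and nondecreasing, and equal to $1$ for large
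arguments. Abbreviate $h=h(s,\theta)$ and $\tilde h=h(s,\tilde\theta)$, and define
$$y(s,\theta)=\int_\Gamma\beta(h-\tilde h)\,d\tilde\theta,\qquad
I(s)=\int_\Gamma y\,h_s\,d\theta.$$
Then $|y|\leq1$. Since $\beta'$ is even and nonnegative, symmetrising in
$\theta,\tilde\theta$ gives
\begin{align*}
\int_\Gamma y_sh_s\,d\theta
&=\frac12\iint\beta'(h-\tilde h)(h_s-\tilde h_s)^2\,d\theta\,d\tilde\theta\geq0,\\
\int_\Gamma y_\theta h_\theta\,d\theta
&\geq\iint\beta'(h-\tilde h)|h_\theta||\tilde h_{\tilde\theta}|\,d\theta\,d\tilde\theta
=\iint\beta'(u-\tilde u)N(s,u)N(s,\tilde u)\,du\,d\tilde u=:D(s).
\end{align*}
Differentiating $I$ and integrating by parts in $\theta$, we obtain
\begin{equation}\label{Iprime}
I'(s)\geq\int_\Gamma y\,h_{ss}\,d\theta\geq
D(s)-\int_\Gamma|h_{ss}+h_{\theta\theta}|\,d\theta-\sum_{\partial\Gamma}|h_\theta|.
\end{equation}
In invariant terms,
$$I(s)=\int_{\Gamma_s}\int_{\Gamma_s}\beta\big(h(x)-h(\tilde x)\big)
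\Big\langle\nabla h,\frac{\nabla G}{|\nabla G|}\Big\rangle(x)\,
|\nabla G|(\tilde x)\,dl(\tilde x)\,dl(x).$$
The integrand is bounded for bounded $s$, so the length bound near the critical points
shows that $I$ extends continuously across the critical values. Also
$|I(s)|\leq\|\nabla h\|_\infty\Length(\Gamma_s)\to0$ as $s\to\pm\infty$. Integrating
\eqref{Iprime} over $\R$ and using conformal invariance, we find
$$\int_\R D(s)\,ds\leq\int_M|\Delta h|\dv+\int_{\partial M}|\partial_\eta h|\,dl.$$
Finally, replace $\beta$ by $\beta(\cdot/\ep)$ and let $\ep\downarrow0$. For regular
$s$ the function $N(s,\cdot)$ is integrable, so its convolution with $\beta'$ tends to
$2N(s,\cdot)$ almost everywhere. Fatou's lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{int_thm}]
Apply Lemma \ref{mult} to $h=h_e$. We have $\Delta h_e=2\langle\Hv,e\rangle$ and
$\int N(s,u)\,du=\int_{\Gamma_s}|\langle T,e\rangle|\,dl$, where $T$ is a unit tangent
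to $\Gamma_s$. Since $N^2\geq N$,
$$2\int_\R\int_{\Gamma_s}|\langle T,e\rangle|\,dl\,ds\leq
2\int_M|\langle\Hv,e\rangle|\dv+\int_{\partial M}|\langle\eta,e\rangle|\,dl.$$
Averaging over $e\in S^{n-1}$ and using \eqref{distG} gives
$$2\operatorname{dist}_M(p,q)\leq2\int_M|\Hv|\dv+\Length(\partial M).$$
If $M$ is closed, then the regular level sets $\Gamma_s$ consist of closed curves, so
$N$ is even almost everywhere. In that case $N^2\geq2N$, and the left-hand side may be
doubled. It remains to take the supremum over interior points $p$ and $q$.
\end{proof}

Our last task is to construct the counterexample. We wrinkle a long cylinder while
keeping its cross-sections convex. The extra mean curvature is governed by the motion
of the curved parts of the cross-section. By moving mainly the flat parts, and
alternating which parts are flat, we lengthen every path at little cost.

\begin{proof}[Proof of Theorem \ref{counter}]
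We first find a smooth function $u(x,z)$, of period $2\pi$ in $x$ and $2$ in $z$,
vanishing for $z$ near $0$, such that $u_{xx}<1$ and
\begin{equation}\label{PQ}
Q:=\int_0^2\!\int_0^{2\pi}u_z^2(1-u_{xx})\,dx\,dz<\pi P,\qquad\text{where }
P:=\min_x\int_0^2u_z^2\,dz.
\end{equation}
Extend $-\frac12x(2\pi-x)$ periodically from $[0,2\pi]$, and mollify at a small scale
$\delta$ to obtain $\chi$. Then $1-\chi''$ is nonnegative, has integral $2\pi$ over a
period, and is supported where $|\chi|\leq2\pi\delta$. Moreover
$\chi(x)^2+\chi(x+\pi)^2\geq1$ for all $x$. Choose a nonzero
$a\in C_c^\infty((0,1))$ with $0\leq a<1$ and
$\int a'^2(1-a)\leq\delta\int a'^2$. For this it suffices to let $a$ oscillate rapidly
enough between $1-\delta/2$ and $1-\delta/4$ on a subinterval. For $0\leq z\leq2$, set
$$u(x,z)=a(z)\chi(x)+a(z-1)\chi(x+\pi).$$
Then $P\geq\int a'^2$. The identity $1-a\chi''=(1-a)+a(1-\chi'')$ shows that
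$u_{xx}<1$, and that $Q\leq C\delta\int a'^2$ for an absolute constant $C$. We fix
$\delta$ small enough for \eqref{PQ} to hold.

For a large integer $j$, consider the surface given in cylindrical coordinates by
$$r=R(\theta,z):=1+j^{-2}u(j\theta,z),$$
and let $\Sigma_j$ be the period $0\leq z\leq2$. As $j\to\infty$ we have $R\to1$ in
$C^1$ and $R_{\theta z},R_{zz}\to0$ uniformly, while $R_{\theta\theta}=u_{xx}$. So both
$2H$ and the curvature of the horizontal sections equal $1-u_{xx}+o(1)$, and they are
positive for large $j$.

To compute the total mean curvature, let $\phi(\alpha,z)$ be the support function of
the section at height $z$, in terms of the normal angle $\alpha$. The surface is
parametrised by $(\phi\,\mathbf n+\phi_\alpha\mathbf n',z)$, where
$\mathbf n=(\cos\alpha,\sin\alpha)$. With $\varrho=\phi+\phi_{\alpha\alpha}$, its first
and second fundamental forms are
$$(\varrho\,d\alpha+\phi_{\alpha z}dz)^2+(1+\phi_z^2)\,dz^2\qquad\text{and}\qquad
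\frac{\varrho\,d\alpha^2-\phi_{zz}\,dz^2}{\sqrt{1+\phi_z^2}}.$$
Integrating by parts in $z$ and then in $\alpha$, we get
$$\int_{\Sigma_j}2H\dv
=\iint\Big(1+\frac{\phi_{\alpha z}^2-\varrho\,\phi_{zz}}{1+\phi_z^2}\Big)d\alpha\,dz
=\iint(1+\phi_z\arctan\phi_z)\,d\alpha\,dz.$$
Here $\phi_z$ is the normal velocity of the sections, namely
$RR_z/\sqrt{R^2+R_\theta^2}=j^{-2}(u_z+o(1))$, and on each section
$d\alpha=(1-u_{xx}+o(1))\,d\theta$. Hence
\begin{equation}\label{cost}
\int_{\Sigma_j}H\dv=2\pi+\tfrac12j^{-4}(Q+o(1)).
\end{equation}
To bound distances from below, note that in the coordinates $(\theta,z)$ the metric has
$$g_{\theta\theta}=1+O(j^{-2}),\qquad g_{\theta z}=O(j^{-3}),\qquad
g_{zz}=1+j^{-4}u_z^2.$$
On $\Sigma_j$, the function $f=z+\frac12j^{-4}\int_0^zu_z(j\theta,\zeta)^2\,d\zeta$ has
$f_z=1+\frac12j^{-4}u_z^2$ and $f_\theta=O(j^{-3})$, so $|\nabla f|=1+O(j^{-6})$. It
vanishes at $z=0$ and is at least $2+\frac12j^{-4}P$ at $z=2$. The distance $d_j$
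between the two ends of $\Sigma_j$ therefore satisfies
$$d_j\geq2+\tfrac12j^{-4}(P+o(1)).$$
By \eqref{PQ} and \eqref{cost}, we can fix $j$ with $\pi d_j>\int_{\Sigma_j}H\dv$.

Stack $L$ periods. Near its ends the resulting tube is the unit cylinder, so we can
close it with two fixed smooth convex caps having $H>0$. This gives an embedded sphere
with intrinsic diameter at least $Ld_j$, whose total mean curvature is
$L\int_{\Sigma_j}H\dv$ plus a constant independent of $L$. Taking $L$ large proves the
theorem.
\end{proof}

\end{document}
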